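\documentclass[a4paper,twoside,11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title{Resilience of the sharp Khinchin--Kahane inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Lata\l a and Oleszkiewicz (1994) says that, among Rademacher sums $S$ in normed spaces, the ratio $\|S\|_2/\|S\|_1$ is largest for two equal summands. We prove that the same sum is extremal in an explicit larger region of exponents. In particular, $\|S\|_3\le 2^{2/3}\|S\|_1$ and $\|S\|_2\le 2^{1/4}\|S\|_{4/3}$ in every normed space. We also find the asymptotics, as $p\to0$, of the largest $q$ for which this sum maximizes $\|S\|_q/\|S\|_p$, and we show that the vector and scalar constants coincide near $(p,q)=(2,4)$. Thus Kwapie\'n's conjecture holds on an open set of exponents containing the classical cases. The main tool is a stability estimate for the Lata\l a--Oleszkiewicz inequality with optimal constants.
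\end{abstract}

\maketitle

\section{Introduction}

Let $0<p<q<\infty$ and let $\e_1,\e_2,\ldots$ be independent uniform random signs. We study the moments $\|S\|_r=(\E\|S\|^r)^{1/r}$ of Rademacher sums
\[
S=\e_1x_1+\cdots+\e_nx_n,
\]
where $x_1,\ldots,x_n$ lie in a normed space. Kahane \cite{Kah64} proved that
\begin{equation}\label{eq:kahane}
\|S\|_q\le K_{p,q}\|S\|_p
\end{equation}
with a constant depending only on $p$ and $q$. We write $K_{p,q}$ for the least such constant, and $K^\R_{p,q}$ for the least one valid for real coefficients.
\smallskip
\begin{center}
\emph{Question. What is the value of $K_{p,q}$? Is it equal to $K_{p,q}^\R$?}
\end{center}
\smallskip
A conjecture attributed to Kwapie\'n predicts that the two constants always agree (see \cite{LO94,Ole14} for background). The sum $\e_1+\e_2$ and the central limit theorem give
\begin{equation}\label{eq:lower}
K_{p,q}\ge K^\R_{p,q}\ge\max\Big\{2^{\frac1p-\frac1q},\ \frac{\|G\|_q}{\|G\|_p}\Big\},
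\end{equation}
where $G$ is a standard Gaussian variable. We discuss these two candidates in turn.

\subsection{Two signs}
Szarek \cite{Sza76} showed that $K^\R_{1,2}=\sqrt2$, and Haagerup \cite{Haa81} showed that $K^\R_{p,2}=2^{1/p-1/2}$ exactly when $p\le1.847\ldots$. The value $K_{1,3}^\R=2^{2/3}$ follows from Szarek's theorem and the scalar inequality $\E|S|^3\le2\,\E|S|\,\E S^2$ of Tang and Tkocz \cite{TT26}. In normed spaces, Lata\l a and Oleszkiewicz \cite{LO94} proved that $K_{1,2}=\sqrt2$. By H\"older's inequality, this gives
\begin{equation}\label{eq:two}
K_{p,q}=K^\R_{p,q}=2^{\frac1p-\frac1q}
\end{equation}
for $p\le1$ and $q\le2$. We have not found \eqref{eq:two} in the literature for any pair with $p>1$ or $q>2$. Our first theorem goes past both bounds.

\begin{theorem}\label{thm:small}
Let $0<p<q$. Identity \eqref{eq:two} holds if $q\le2$ and $p\le\frac43$. It also holds if $2\le q\le3$ and $p\le\frac{6q}{7q-3}$. In particular, Rademacher sums in every normed space satisfy the sharp inequalities
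\[
\E\|S\|^3\le4\big(\E\|S\|\big)^3\qquad\text{and}\qquad\|S\|_2\le2^{1/4}\|S\|_{4/3}.
\]
\end{theorem}

Some restriction on $q$ is necessary: the sum $\e_1+\e_2+\e_3+\e_4$ shows that $K_{1,q}^\R>2^{1-1/q}$ for $q=4.1$. For $p\le1$, let $q_*(p)$ be the supremum of those $q$ for which \eqref{eq:two} holds. By Lemma \ref{lm:monotone} below, \eqref{eq:two} then holds for all $q\in(p,q_*(p))$. We locate this threshold for small $p$.

\begin{theorem}\label{thm:zero}
As $p\to0$, we have $q_*(p)=\big(\frac12e^{1-\gamma}+o(1)\big)4^{1/p}$, where $\gamma$ is Euler's constant.
\end{theorem}

\subsection{The Gaussian limit}
The equality $K^\R_{p,q}=\|G\|_q/\|G\|_p$ holds for $p=2$ \cite{Haa81}, for even integers $p,q$ \cite{NO12} and for $p=4$ \cite{BMNO25}. In normed spaces, the method of Kwapie\'n, Lata\l a and Oleszkiewicz \cite{KLO96,Ole99} gives $K_{2,4}=3^{1/4}$, and Oleszkiewicz \cite{Ole14} determined the asymptotics of $K_{p,q}$ for large exponents. We show that the pair $(2,4)$ is not an isolated case of the conjecture.

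\begin{theorem}\label{thm:gauss}
There is $\delta>0$ such that $K_{p,q}=K_{p,q}^\R$ whenever $|p-2|<\delta$ and $|q-4|<\delta$. In particular, $K_{2,q}=\|G\|_q$ for $|q-4|<\delta$.
\end{theorem}

We do not compute $\delta$, and we do not settle the conjecture for general $p$ and $q$.

\subsection{Methods}
We adapt the scheme by which Eskenazis, Nayar and Tkocz \cite{ENT24} carried the inequalities of Ball and Szarek over to sections and projections of $\ell_p$ balls. It starts from a known sharp inequality and separates two regimes. For Theorems \ref{thm:small} and \ref{thm:zero} they are the following.

\smallskip
\noindent\emph{Case 1. The sum is far from $(\e_1+\e_2)x$.} A dimension-free stability estimate gives a deficit in the known inequality, and this deficit pays for the change of exponents.

\smallskip
\noindent\emph{Case 2. The sum is close to $(\e_1+\e_2)x$.} We split off the two dominant summands and apply the known inequality again to a shorter sum.

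\smallskip
The stability estimate used in \cite{ENT24} rests on characteristic functions and concerns real coefficients only. The main new step here is Theorem \ref{thm:stab}, which shows that in Case 1 the bound $\|S\|_2\le\sqrt2\|S\|_1$ improves to $\|S\|_2\le\frac43\|S\|_1$ in every normed space. To prove it, we split off \emph{every} pair of summands and use induction on $n$. For a shortest counterexample, this forces the degree two Walsh coefficients of $\|S\|^2$ to be so large that $K_{2,4}=3^{1/4}$ is violated. For real coefficients, propagating an improved bound by induction goes back to Szarek \cite{Sza76}, and merging two coefficients appears in Tomaszewski's proof \cite{Tom87}.

Theorem \ref{thm:gauss} is proved along similar lines. Equicontinuity of moments and stability of the $L_2$--$L_4$ inequality reduce it to norms which are close to the modulus of one linear functional. We then show that this functional has a moment ratio at least as large as that of the norm.

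\section{Preliminaries}

We may assume that the space is real and finite dimensional, that $n\ge2$ and that $S\ne0$. We view $f=\|S\|$ as an even function on $\{-1,1\}^n$ and put $m_r=\E f^r$. The Euclidean norm is denoted by $|\cdot|$, and $C$ stands for universal constants. We write
\[
T=\big\{(x^*(x_1),\ldots,x^*(x_n)):\ \|x^*\|\le1\big\},\qquad\text{so that}\qquad f(\e)=\max_{t\in T}\langle t,\e\rangle .
\]
We shall use Borell's bound $K_{2,q}\le\sqrt{q-1}$ for $q>2$ \cite{Bor79}. By \eqref{eq:lower}, proving \eqref{eq:two} amounts to proving that every $S$ satisfies
\begin{equation}\label{eq:goal}
2^{1/q}\|S\|_q\le2^{1/p}\|S\|_p.
\end{equation}

\begin{lemma}\label{lm:monotone}
If $S$ satisfies \eqref{eq:goal} for $p<q$, then it does so for all $p'<q'$ with $0<p'\le p$ and $q'\le q$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:goal} says that the chord of the convex function $u\mapsto\log\|S\|_{1/u}$ over $[1/q,1/p]$ has slope at least $-\log2$. Moving the endpoints to the right does not decrease the slope.
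\end{proof}

\subsection{Norms on the discrete cube}
This subsection recalls the method of \cite{LO94,KLO96,Ole99}. For $u:\{-1,1\}^n\to\R$, let $u^{(i)}$ be $u$ composed with the flip of the $i$-th sign, and set
\[
D_iu=\tfrac12\big(u-u^{(i)}\big),\qquad L=\sum_{i=1}^nD_i,\qquad\widehat u(U)=\E\, u\prod_{i\in U}\e_i .
\]
The $D_i$ are orthogonal projections, and $\E\, uLu=\sum_i\E(D_iu)^2=\sum_U|U|\,\widehat u(U)^2$. If $u$ is even, only sets of even size contribute, so $\E\, uLu\ge2\Var u$. If $\psi$ is of class $C^1$ and $\varphi'=(\psi')^2$, then $(\psi(a)-\psi(b))^2\le(a-b)(\varphi(a)-\varphi(b))$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{eq:chain}
\E\,\psi(u)L\psi(u)\le\E\,\varphi(u)Lu .
\end{equation}
For each $\e$, choose $\tau=\tau(\e)\in T$ with $f(\e)=\langle\tau,\e\rangle$. Since $f^{(i)}\ge f-2\e_i\tau_i$, we have
\begin{equation}\label{eq:kappa}
\kappa_i\eqdef\e_i\tau_i-D_if\ge0,\qquad\kappa\eqdef\sum_{i=1}^n\kappa_i=f-Lf,\qquad\E\kappa=m_1 .
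\end{equation}
In particular $Lf\le f$, and so for every $\psi\in C^1[0,\infty)$,
\begin{equation}\label{eq:poincare}
2\Var\psi(f)\le\E\Big[f\int_0^f\psi'(s)^2\,\mathrm ds\Big].
\end{equation}
The choices $\psi(s)=s$, $s^2$ and $s^{4/3}$ give, respectively,
\begin{equation}\label{eq:known}
m_2\le2m_1^2,\qquad m_4\le3m_2^2,\qquad m_{8/3}\le\tfrac{15}7m_{4/3}^2 .
\end{equation}

\subsection{Splitting off two summands}
Let $Y$ be a Rademacher sum and $z$ a vector. The symmetry of $Y$, convexity and the bound $\big|\|z+Y\|-\|z\|\big|\le\|Y\|$ show that, for $r\ge1$,
\begin{equation}\label{eq:shift}
\|z\|\le\E\|z+Y\|,\qquad\|Y\|_r\le\|z+Y\|_r,\qquad\Var\|z+Y\|\le\E\|Y\|^2 .
\end{equation}
The two \emph{contractions} of $S$ along a pair $i<j$ are the sums of $n-1$ terms
\[
S^\pm=\e_i(x_i\pm x_j)+\sum_{k\ne i,j}\e_kx_k .
\]
They describe $S$ conditioned on $\e_i\e_j=\pm1$, and replacing $x_j$ by $-x_j$ interchanges them. Thus
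\begin{equation}\label{eq:contr}
\E\|S^\pm\|^r=m_r\pm\widehat{f^r}(\{i,j\}),
\end{equation}
and \eqref{eq:goal} is equivalent to
\begin{equation}\label{eq:goal-split}
\big(\E\|S^+\|^q+\E\|S^-\|^q\big)^{1/q}\le\big(\E\|S^+\|^p+\E\|S^-\|^p\big)^{1/p}.
\end{equation}

\begin{lemma}\label{lm:split}
The variable $R=\|S^+\|-\E\|S^+\|$ and its positive part $R_+$ satisfy
\[
\E R^2\le\E\|S^-\|^2\le2\big(\E\|S^-\|\big)^2\qquad\text{and}\qquad\|R_+\|_r\le\|S^-\|_r\quad\text{for }r\ge1 .
\]
\end{lemma}

\begin{proof}
Let $Y=\sum_{k\ne i,j}\e_kx_k$ and $z_\pm=x_i\pm x_j$. Then $\|S^\pm\|$ has the law of $\|z_\pm+Y\|$. By \eqref{eq:shift}, we have $\E R^2\le\E\|Y\|^2$, $\|z_++Y\|-\E\|z_++Y\|\le\|Y\|$ and $\|Y\|_r\le\|S^-\|_r$. It remains to apply \eqref{eq:known} to $S^-$.
\end{proof}

\subsection{Stability estimates}
We measure the distance from $S$ to the sums $(\e_i\pm\e_j)x$ by
\[
d(S)\eqdef\min\Big\{\frac{\E\|S'\|}{\E\|S\|}:\ S'\text{ is a contraction of }S\Big\}\in[0,1].
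\]
It vanishes exactly on those sums.

\begin{theorem}\label{thm:stab}
Every nonzero Rademacher sum of $n\ge2$ vectors in a normed space satisfies
\[
\frac{\E\|S\|^2}{(\E\|S\|)^2}\le2-\min\Big\{\frac53d(S),\ \frac29\Big\}.
\]
In particular, the ratio is at most $\frac{16}9$ when $d(S)\ge\frac2{15}$.
\end{theorem}

Neither constant can be increased. The coefficients $(1,1,1,1)$ give $d=\frac23$ and ratio $\frac{16}9$. The coefficients $(s,s,1,1)$ with $s>7$ give $d=\frac2{2s+1}$ and ratio $2-2d+\frac52d^2$, and we may let $s\to7$.

For real coefficients, stability of Szarek's inequality was proved by De, Diakonikolas and Servedio \cite{DDS16} and made explicit in \cite{ENT24}. Its sharp form, in terms of the Euclidean distance between coefficient vectors, is due to Xie \cite{Xie26}, following Fang and Wang \cite{FW26}. The vector $(1,1,1,1)$ is extremal there too. Our proof does not use these results.

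The second estimate says that near equality in $m_4\le3m_2^2$ forces one functional to carry almost all of the second moment.

\begin{proposition}\label{prop:stab4}
If $m_2=1$, then $\max_{t\in T}|t|\ge1-\frac32(3-m_4)^{2/3}$.
\end{proposition}

Both estimates are proved in Section \ref{sec:stab}.

\section{Small moments}

\subsection{Auxiliary estimates}
We first convert the deficit in Theorem \ref{thm:stab} into bounds for other moments.

\begin{lemma}\label{lm:third}
If $m_1=1$ and $m_2\le\frac{16}9$, then $m_3<4$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:poincare} for $\psi(s)=s+s^2$ reads
\[
2(m_2+2m_3+m_4)-2(1+m_2)^2\le m_2+2m_3+\tfrac43m_4 .
\]
Therefore $2m_3+\frac23m_4\le2+3m_2+2m_2^2\le\frac{1106}{81}<14$. If $m_3\ge4$, then $m_4\ge m_3^2/m_2\ge9$ and $2m_3+\frac23m_4\ge14$, a contradiction.
\end{proof}

\begin{lemma}\label{lm:fourthirds}
If $m_1=1$ and $m_2\le\frac{16}9$, then $m_2\le\sqrt2\,m_{4/3}^{3/2}$.
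\end{lemma}

\begin{proof}
We use the identity
\begin{multline*}
(11y^2-22y+10)^2(2057y^4+8228y^3+11088y^2+3960y+900)\\
=248897y^8-1192576y^6+2583592y^4-1703680y^3+90000 .
\end{multline*}
Dividing by $248897$ and rounding each coefficient upwards gives
\[
y^8-4.7914y^6+10.3802y^4-6.8449y^3+0.3616\ge0,\qquad y\ge0 .
\]
Substitute $y=f^{1/3}$, take expectations and use the last bound in \eqref{eq:known}. This yields
\[
\tfrac{15}7m_{4/3}^2+10.3802\,m_{4/3}\ge4.7914\,m_2+6.4833 .
\]
Write $m_2=\sqrt2z^3$ and suppose that the lemma fails, that is, $m_{4/3}<z^2$. Then
\[
F(z)\eqdef\big(\tfrac{15}7z^4+10.3802z^2\big)-\big(4.7914\sqrt2z^3+6.4833\big)>0 .
\]
The function $F$ increases on $(0,\infty)$, since $F'(z)\ge z(8z^2-21z+20)>0$. Moreover, $z\le z_1$, where $\sqrt2z_1^3=\frac{16}9$. As $z_1^2=(128/81)^{1/3}<1.1648$, we get $F(z)\le F(z_1)<14.999-15.001<0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:small}}
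Normalize $m_1=1$. By Lemma \ref{lm:monotone}, it suffices to prove \eqref{eq:goal} for the pair $(\frac43,2)$ and for the pairs $(\frac{6q}{7q-3},q)$ with $2\le q\le3$.

\subsubsection{Far from the extremizer}
Suppose that $d(S)\ge\frac2{15}$. Theorem \ref{thm:stab} gives $m_2\le\frac{16}9$, so Lemma \ref{lm:fourthirds} settles the pair $(\frac43,2)$. Next, $2m_2\le\frac{32}9<2^{11/6}$ because $2^{19}<3^{12}$, and $2m_3<2^3$ by Lemma \ref{lm:third}. For $2\le q\le3$, H\"older's inequality gives
\[
2m_q\le(2m_2)^{3-q}(2m_3)^{q-2}\le2^{(7q-3)/6}.
\]
With $p=\frac{6q}{7q-3}\ge1$, we conclude that $2^{1/q}\|S\|_q\le2^{1/p}\le2^{1/p}\|S\|_p$.

\subsubsection{Near the extremizer}
Suppose that $d(S)<\frac2{15}$. After changing the sign of one vector if necessary, we can choose a pair whose contractions satisfy
\begin{equation}\label{eq:near}
\E\|S^+\|=\alpha,\qquad\E\|S^-\|=\lambda\alpha,\qquad\text{where }\alpha=2-d(S)>1\text{ and }0\le\lambda<\tfrac1{14}.
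\end{equation}
We prove \eqref{eq:goal-split} for $(p,q)=(\frac43,3)$, which covers all the required pairs by Lemma \ref{lm:monotone}. The Cauchy--Schwarz inequality and \eqref{eq:known}, applied to $S^-$, give $\E\|S^-\|^3\le\sqrt{24}(\lambda\alpha)^3\le5(\lambda\alpha)^3$. By Lemma \ref{lm:split},
\[
\E\|S^+\|^3+\E\|S^-\|^3=\alpha^3+3\alpha\E R^2+\E R^3+\E\|S^-\|^3\le\alpha^3(1+6\lambda^2+10\lambda^3)\le\alpha^3(1+7\lambda^2).
\]
On the other hand, Jensen's inequality gives
\[
\big(\E\|S^+\|^{4/3}+\E\|S^-\|^{4/3}\big)^{9/4}\ge\alpha^3(1+\lambda^{4/3})^{9/4}\ge\alpha^3\big(1+\tfrac94\lambda^{4/3}\big).
\]
Since $7\lambda^{2/3}<\frac75<\frac94$, the theorem follows.\hfill$\Box$

\section{Moments of order near zero}

\subsection{Auxiliary estimates}
The first lemma compares strong and weak moments. Comparisons of this kind are the subject of \cite{Ole14}. We derive the version we need from two theorems of Talagrand.

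\begin{lemma}\label{lm:weak}
If $m_1=1$, $q\ge2$ and $0<\eta\le1$, then $\|S\|_q\le e^\eta\max_{t\in T}\|\langle t,\e\rangle\|_q+C\eta^{-1/2}$.
\end{lemma}

\begin{proof}
We have $\E\max_{t\in T}|\langle t,\e\rangle|=1$. The Sudakov minoration for Rademacher processes \cite[Theorem 4.15]{LT91} provides a universal $C_0$ such that, for every $\rho>0$, the set $T$ is covered by at most $\exp(C_0^2/\rho^2)$ translates of $C_0B_1^n+\rho B_2^n$ with centers in $T$. Here $B_r^n$ is the unit ball of $\ell_r^n$.

Take $\rho=C_0/\sqrt{\eta q}$. Write each $t\in T$ as $t'+u_t+v_t$, where $t'$ is a center, $u_t\in C_0B_1^n$ and $|v_t|\le\rho$. Let $Z=\sup_t|\langle v_t,\e\rangle|$. Then $Z\le2f+C_0$, so a median $M$ of $Z$ is at most $2\E Z\le4+2C_0$. The concentration inequality $\PP\{|Z-M|>s\}\le4e^{-s^2/(8\rho^2)}$ \cite[Theorem 4.7]{LT91} gives $\|Z\|_q\le C(1+\rho\sqrt q)$. Finally, $f\le\max_{t'}|\langle t',\e\rangle|+C_0+Z$, and the maximum runs over at most $e^{\eta q}$ points. Bounding its $q$-th power by the corresponding sum proves the lemma.
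\end{proof}

The second lemma uses the critical index decomposition from the theory of linear threshold functions (see \cite{Ser07,DDS16}).

\begin{lemma}\label{lm:scalar}
For all sufficiently small $p>0$, all $q\ge2$ and all $t\in\R^n$, the sum $X=\langle t,\e\rangle$ satisfies
\[
\|X\|_q\le\frac{2|t|}{p^2}+(1+Cp)\frac{\|G\|_q}{\|G\|_p}\|X\|_p .
\]
\end{lemma}

\begin{proof}
Assume that $t_1\ge\cdots\ge t_n\ge t_{n+1}=0$ and put $s_i=(\sum_{j\ge i}t_j^2)^{1/2}$. Let $k\le n+1$ be the first index with $t_k\le p^2s_k$. For $i<k$ we have $s_i-s_{i+1}\ge t_i^2/(2s_i)\ge p^2t_i/2$, so $\sum_{i<k}t_i\le2|t|/p^2$. Haagerup's bound $K_{2,q}^\R=\|G\|_q$ therefore gives $\|X\|_q\le2|t|/p^2+s_k\|G\|_q$.

If $s_k>0$, let $X'=s_k^{-1}\sum_{i\ge k}t_i\e_i$. By the Berry--Esseen theorem, the distribution functions of $X'$ and $G$ differ by at most $p^2$. Hence $\PP\{|z+X'|>s\}\ge\PP\{|G|>s\}-2p^2$ for all $z\in\R$ and $s>0$. Integration against $ps^{p-1}$ over $(0,2^{1/p})$ yields
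\[
\E|z+X'|^p\ge\E\min\{|G|^p,2\}-4p^2\ge(1-Cp^2)\E|G|^p .
\]
Conditioning on $\e_1,\ldots,\e_{k-1}$, we get $\|X\|_p\ge(1-Cp)s_k\|G\|_p$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zero}}
Fix $\theta>0$ and set $q=\frac12\theta^2e^{1-\gamma}4^{1/p}$. As $p\to0$, we have $\|G\|_p\to(2e^\gamma)^{-1/2}$ and $\|G\|_q\sim\sqrt{q/e}$. Hence
\[
\|G\|_q/\|G\|_p=(\theta+o(1))\,2^{\frac1p-\frac1q}.
\]
If $\theta>1$, then \eqref{eq:lower} and Lemma \ref{lm:monotone} show that $q_*(p)\le q$ for small $p$.

Now let $\theta<1$ and let $p$ be small in terms of $\theta$. Suppose that a sum $S$ with $m_1=1$ violates \eqref{eq:goal}. Choose $\eta\in(0,1]$ with $e^\eta\theta<1$. Every $t\in T$ has $|t|^2\le m_2\le2$, so Lemmas \ref{lm:weak} and \ref{lm:scalar} give
\[
\|S\|_q\le(e^\eta\theta+o(1))2^{\frac1p-\frac1q}\|S\|_p+O_\theta(p^{-2})\le(e^\eta\theta+o(1))\|S\|_q+O_\theta(p^{-2}),
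\]
uniformly in $S$. Consequently,
\begin{equation}\label{eq:poly}
\|S\|_q=O_\theta(p^{-2}).
\end{equation}
By H\"older's inequality, every bounded nonzero random variable $Z\ge0$ satisfies
\begin{equation}\label{eq:holder}
\E Z^p\ge(\E Z)^p\Big(\frac{(\E Z)^2}{\E Z^2}\Big)^{1-p}\ge(\E Z)^p\,\frac{(\E Z)^2}{\E Z^2}.
\end{equation}

\subsubsection{Far from the extremizer}
If $d(S)\ge\frac2{15}$, then Theorem \ref{thm:stab} and \eqref{eq:holder} give $m_p\ge\frac9{16}$. Since \eqref{eq:goal} fails, $\|S\|_q>\frac12(\frac98)^{1/p}$. This contradicts \eqref{eq:poly} for small $p$.

\subsubsection{Near the extremizer}
If $d(S)<\frac2{15}$, take $\alpha,\lambda$ as in \eqref{eq:near} and put $z=\|S^-\|_q/\alpha$. Then $z\le2^{1/q}\|S\|_q=O_\theta(p^{-2})$. Borell's bound and \eqref{eq:known} also give $z\le\sqrt{2q}\,\lambda$. As $q\le4^{1/p}$, it follows that $z^p\le4\lambda^p$. By Lemma \ref{lm:split} and \eqref{eq:holder},
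\[
\big(\E\|S^+\|^q+\E\|S^-\|^q\big)^{p/q}\le\big(\|S^+\|_q+\|S^-\|_q\big)^p\le\alpha^p(1+2z)^p
\]
and
\[
\E\|S^+\|^p+\E\|S^-\|^p\ge\alpha^p\big(1-2\lambda^2+\tfrac12\lambda^p\big)\ge\alpha^p\big(1+\tfrac14\lambda^p\big)\ge\alpha^p\big(1+\tfrac1{16}z^p\big).
\]
If $z\le1$ and $p\le\frac1{32}$, then $(1+2z)^p\le1+2pz\le1+\frac1{16}z^p$. If $z>1$, then $z=O_\theta(p^{-2})$ gives $(1+2z)^p=1+o(1)\le1+\frac1{16}z^p$ for small $p$. So \eqref{eq:goal-split} holds, a contradiction. We conclude that $q_*(p)\ge q$ for small $p$.\hfill$\Box$

\section{Moments near the second and the fourth}

\subsection{Auxiliary estimates}
In this subsection we assume that $\max_{t\in T}|t|=1$, and we fix $t\in T$ with $|t|=1$. We set
\[
X=\langle t,\e\rangle,\qquad h=f-|X|\ge0,\qquad\beta=\max_i|t_i|,\qquad\mu_r=\E\, h|X|^r .
\]
The first lemma shows that the excess $h$ cannot be concentrated where $|X|$ is large.

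\begin{lemma}\label{lm:linear}
If $\beta\le\frac1{16}$, then $\mu_{7/2}\le\frac52\sqrt\beta\,\mu_{5/2}+\big(\frac52+15\sqrt\beta\big)\mu_{3/2}$.
\end{lemma}

\begin{proof}
Let $k=f-X\ge0$. Since $D_iX=t_i\e_i$ and $\langle t,\tau\rangle\le1$, we obtain from \eqref{eq:kappa} that
\begin{equation}\label{eq:direction}
\sum_it_i\e_iD_ik=\langle t,\tau\rangle-1-\sum_it_i\e_i\kappa_i\le\beta\kappa=\beta(k-Lk).
\end{equation}
Put $c=\sqrt\beta\ge4\beta$, $\omega(s)=(s-c)_+^{5/2}$ and $\Omega=\omega(X)$. By Taylor's formula, $D_i\Omega=t_i\e_i\omega'(X)-t_i^2\theta_i$, where
\[
0\le\theta_i\le\tfrac{15}4\big(X-\tfrac c2\big)_+^{1/2}\le\Theta\eqdef\tfrac{15}{2c}X_+^{3/2}.
\]
Using $D_i(\e_i\Omega)=\e_i(\Omega-D_i\Omega)$ and $\omega(s)\le s\omega'(s)$, we get
\[
\sum_it_iD_i(\e_i\Omega)\ge X\omega(X)-\omega'(X)-\beta\Theta\qquad\text{and}\qquad\Omega-L\Omega\le\Theta .
\]
Multiply \eqref{eq:direction} by $\Omega$ and take expectations. As the $D_i$ are self-adjoint and $k\ge0$, this gives
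\[
\E\, k\big(X\omega(X)-\omega'(X)\big)\le2\beta\,\E\, k\Theta=15\sqrt\beta\,\E\, kX_+^{3/2}.
\]
For $s\ge0$ we have $s\omega(s)\ge s^{7/2}-\frac52cs^{5/2}$ and $\omega'(s)\le\frac52s^{3/2}$. Finally, $k=h$ on $\{X>0\}$ and $h$ is even, so $\E\, kX_+^r=\mu_r/2$ for $r>0$.
\end{proof}

The second lemma will control rare large values of $h$.

\begin{lemma}\label{lm:rare}
Let $w=f^2-\frac{21}{20}X^2-10^{-5}$ and $P=\PP\{w>0\}$. If $0<P<e^{-6}$, then
\[
\E w_+^4\le P\Big(\frac8{\log(1/P)-6}\Big)^4 .
\]
\end{lemma}

\begin{proof}
We have $L(f^2)\le2fLf\le2f^2$ and $L(X^2)=2X^2-2$, so $Lw\le2w+3$. Let $u=w_+^2$. By \eqref{eq:chain},
\[
\E\, uLu\le\tfrac43\E\, w_+^3Lw\le\tfrac83\E w_+^4+4\E w_+^3 .
\]
The logarithmic Sobolev inequality \cite{Gro75} states that $\E\, u^2\log(u^2/\E u^2)\le2\E\, uLu$. Its left side is at least $\log(1/P)\,\E u^2$ by Jensen's inequality. Therefore
\[
\big(\log(1/P)-6\big)\E w_+^4\le8\E w_+^3\le8(\E w_+^4)^{3/4}P^{1/4}.\qedhere
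\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:gauss}}
If the theorem fails, there is a sequence of exponents $(p,q)\to(2,4)$ and of sums $S$ such that
\begin{equation}\label{eq:bad}
\|S\|_q>K_{p,q}^\R\|S\|_p .
\end{equation}
All limits below are taken along this sequence.

\subsubsection{Reduction to sums near the extremizer}
Normalize $m_2=1$. For $1\le r\le5$ we have $|\frac{\mathrm d}{\mathrm dr}m_r|\le1+m_6\le C$. Thus \eqref{eq:bad}, \eqref{eq:lower} and \eqref{eq:known} imply that $m_4\to3$. Every $t\in T$ has $|t|\le1$, so Proposition \ref{prop:stab4} gives $\max_{t\in T}|t|\to1$.

Rescale so that this maximum equals $1$, and use the notation above. We still have $m_2\to1$ and $m_4\to3$. Since $\E h^2\le m_2-1\to0$ and $h\le f$ is bounded in $L_6$, we have $\|h\|_5\to0$. Hence $3-2\sum_it_i^4=\E X^4\to3$, and
\[
\beta\to0,\qquad\E|X|^p\to1,\qquad\E|X|^q\to3,\qquad\Delta\eqdef\E(f^p-|X|^p)\to0 .
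\]

\subsubsection{Near the extremizer}
We bound the expectation of $f^q-|X|^q\ge0$ over three events which cover the cube.

\smallskip
\noindent$\bullet$ On $\{f\le\frac{21}{20}|X|\}$ we have $f^q-|X|^q\le q(\frac{21}{20})^{q-1}h|X|^{q-1}$. Lemma \ref{lm:linear} and $2\mu_{5/2}\le\mu_{3/2}+\mu_{7/2}$ give $\mu_{7/2}\le(\frac52+o(1))\mu_{3/2}$. The function $r\mapsto\mu_r$ is log-convex or identically zero on $(0,\infty)$, and eventually $p-1\le\frac32$ and $q-1\le\frac72$. Comparing slopes of chords, we get $\mu_{q-1}\le(\frac52+o(1))\mu_{p-1}$. Moreover, $p\mu_{p-1}\le\Delta$ by convexity. So this event contributes at most $(5(\frac{21}{20})^3+o(1))\Delta$, and $5(\frac{21}{20})^3<5.79$.

\smallskip
\noindent$\bullet$ On $\{f\le\frac1{20}\}$ we have $f^q-|X|^q\le qhf^{q-1}\le q\,20^{p-q}(f^p-|X|^p)$. This event contributes at most $(0.01+o(1))\Delta$.

\smallskip
\noindent$\bullet$ On $\{f>\frac{21}{20}|X|,\ f>\frac1{20}\}$, the function $w$ of Lemma \ref{lm:rare} satisfies $w\ge f^2/42$, so $f^q\le Cw_+^4$. On $\{w>0\}$ we have $f^2>10^{-5}$ and $X^2<\frac{20}{21}f^2$, so $f^p-|X|^p\ge1/C$ there. Hence $P\le C\Delta\to0$, and by Lemma \ref{lm:rare} this event contributes at most $o(1)\Delta$.

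\smallskip
Eventually, then, $\E(f^q-|X|^q)\le5.9\Delta$. Since $5.9/3<2$, far enough along the sequence we have
\[
\frac{m_q}{\E|X|^q}\le1+\frac{5.9\Delta}{\E|X|^q}\le1+\frac qp\cdot\frac\Delta{\E|X|^p}\le\Big(\frac{m_p}{\E|X|^p}\Big)^{q/p}.
\]
Thus $\|S\|_q/\|S\|_p\le\|X\|_q/\|X\|_p\le K_{p,q}^\R$, contrary to \eqref{eq:bad}. The value of $K_{2,q}$ now follows from Haagerup's theorem.\hfill$\Box$

\section{Proofs of the stability estimates}\label{sec:stab}

\subsection{The $L_1$--$L_2$ inequality}
We prove Theorem \ref{thm:stab} by induction on $n\ge2$. Normalize $m_1=1$ and write $a_{ij}=\widehat f(\{i,j\})$. Let $S_{ij}$ be the contraction along $i<j$ with the smaller first moment (either one in case of a tie). By \eqref{eq:contr}, $\E\|S_{ij}\|=1-|a_{ij}|$, so $d(S)=1-\max_{i<j}|a_{ij}|$. Lemma \ref{lm:split}, with $S_{ij}$ in the role of $S^-$, gives
\begin{equation}\label{eq:local}
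m_2\le\tfrac12(1+|a_{ij}|)^2+\E\|S_{ij}\|^2\le\tfrac12(1+|a_{ij}|)^2+2(1-|a_{ij}|)^2 .
\end{equation}

\subsubsection*{Case 1}
If $d=d(S)<\frac2{15}$, then \eqref{eq:local} yields $m_2\le2-2d+\frac52d^2\le2-\frac53d$, as required.

\subsubsection*{Case 2}
Suppose that $d(S)\ge\frac2{15}$, so that $|a_{ij}|\le\frac{13}{15}$ for all $i<j$. Assume for contradiction that $m_2>\frac{16}9$. Let
\[
W=\sum_{i<j}a_{ij}^2\qquad\text{and}\qquad H=\sum_{|U|\ge4}\widehat f(U)^2 .
\]
Then $W+H=m_2-1>\frac79$, while $\E fLf\le m_2$ gives $W+3H\le1$. Consequently,
\begin{equation}\label{eq:WH}
W>\tfrac23\qquad\text{and}\qquad H<\tfrac19 .
\end{equation}
The identity $\frac12(1+a)^2+2(1-a)^2=\frac{16}9+\frac52(a-\frac13)(a-\frac{13}{15})$ and \eqref{eq:local} show that
\begin{equation}\label{eq:third}
|a_{ij}|<\tfrac13\qquad\text{for all }i<j .
\end{equation}
The inductive hypothesis enters through the following lemma.

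\begin{lemma}\label{lm:inherit}
Under these assumptions, $\E\|S_{ij}\|^2\le\frac{16}9(1-|a_{ij}|)^2$ for all $i<j$.
\end{lemma}

\begin{proof}
If $n=2$, then $\|S_{ij}\|$ is constant and the claim is clear. Let $n\ge3$ and suppose that the claim fails for some pair. By the inductive hypothesis, $S_{ij}$ has a contraction $S'$ with $\eta\eqdef\E\|S'\|<\frac2{15}$. The two successive contractions involve a set $I$ of three or four of the original indices. Let $Y=\sum_{k\notin I}\e_kx_k$. Then $\E\|Y\|\le\eta$ by \eqref{eq:shift}, so $\E\|Y\|^2\le2\eta^2$. Conditioning on $(\e_i)_{i\in I}$ and using the variance bound in \eqref{eq:shift}, we get
\begin{equation}\label{eq:junta}
m_2\le\sum_{U\subseteq I}\widehat f(U)^2+2\eta^2 .
\end{equation}
If $|I|=3$, then \eqref{eq:third} gives $m_2\le1+\frac13+2\eta^2<\frac{16}9$, a contradiction.

If $|I|=4$, we may relabel the vectors and change their signs so that $S'$ describes $S$ conditioned on $\e_1\e_2=\e_3\e_4=-1$. This preserves \eqref{eq:WH} and \eqref{eq:third}. With $r=\widehat f(\{1,2,3,4\})$, we have
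\[
\eta=\E\, f(1-\e_1\e_2)(1-\e_3\e_4)=1-a_{12}-a_{34}+r .
\]
The numbers $u_1=\frac13-a_{12}$, $u_2=\frac13-a_{34}$ and $u_3=\frac13+r$ add up to $\eta$. They are positive by \eqref{eq:third} and because $r^2\le H<\frac19$. Hence
\[
a_{12}^2+a_{34}^2+r^2=\sum_{k=1}^3\big(\tfrac13-u_k\big)^2\le\tfrac13-\tfrac23\eta+\eta^2 .
\]
The other four pairs in $I$ contribute at most $\frac49$ to \eqref{eq:junta}. Since $\eta<\frac29$, we arrive at $m_2\le\frac{16}9-\frac23\eta+3\eta^2\le\frac{16}9$, again a contradiction.
\end{proof}

Fix $i<j$ and put $a=|a_{ij}|$. Lemma \ref{lm:inherit} and the first inequality in \eqref{eq:local} give
\[
\tfrac{16}9<\tfrac12(1+a)^2+\tfrac{16}9(1-a)^2,\qquad\text{that is,}\qquad41a^2-46a+9>0 .
\]
This convex quadratic is negative at $\frac4{15}$ and at $\frac13$, so \eqref{eq:third} improves to $a<\frac4{15}$. In particular, $2-a>\frac{26}{15}>\sqrt3$. Using \eqref{eq:contr}, Lemma \ref{lm:inherit} and $m_2>\frac{16}9$, we obtain
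\[
\big|\widehat{f^2}(\{i,j\})\big|\ge m_2-\E\|S_{ij}\|^2\ge m_2\big(1-(1-a)^2\big)\ge\sqrt3\,m_2|a_{ij}| .
\]
Square this and sum over all pairs. Parseval's identity and \eqref{eq:WH} give
\[
m_4-m_2^2\ge3m_2^2W>2m_2^2,
\]
which contradicts \eqref{eq:known}. Theorem \ref{thm:stab} is proved.\hfill$\Box$

\subsection{The $L_2$--$L_4$ inequality}
We prove Proposition \ref{prop:stab4}. Let $m_2=1$, $\sigma=\max_{t\in T}|t|$ and $\zeta=3-m_4\ge0$. We may assume that $\zeta\le1$. By \eqref{eq:chain} and \eqref{eq:kappa},
\[
2(m_4-1)\le\E\, f^2L(f^2)\le\tfrac43\E\, f^3Lf=\tfrac43\big(m_4-\E f^3\kappa\big).
\]
So $\E f^3\kappa\le\zeta/2$. As $\E\kappa=m_1\le1$, H\"older's inequality gives $\E f^2\kappa\le(\zeta/2)^{2/3}$.

Put $J=\sum_i\E f^2(D_if)^2$. We have $D_i(f^2)=(f+f^{(i)})D_if$, and $(D_if)^2$ is invariant under the $i$-th flip. Hence $\E\, f^2L(f^2)\le4J$, and so $J\ge1-\zeta/2\ge\frac12$. On the other hand, $|D_if|\le\|x_i\|\le m_1\le1$ by \eqref{eq:shift}. Therefore \eqref{eq:kappa} and the Cauchy--Schwarz inequality give
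\[
J=\sum_i\E\, f^2(D_if)(\e_i\tau_i-\kappa_i)\le\sigma\sqrt J+\E f^2\kappa .
\]
It follows that
\[
\sigma\ge\sqrt J-\frac{(\zeta/2)^{2/3}}{\sqrt J}\ge1-\frac\zeta2-\zeta^{2/3}\ge1-\frac32\zeta^{2/3},
\]
as claimed.\hfill$\Box$

\end{document}
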